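\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}\newcommand{\cV}{\mathcal V}\newcommand{\cE}{\mathcal E}
\newcommand{\oX}{\overline X}\newcommand{\oB}{\overline B}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\trdeg}{trdeg}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}\newtheorem{lem}[prop]{Lemma}\newtheorem{cor}[prop]{Corollary}
\newtheorem{introthm}{Theorem}\newtheorem{introcor}[introthm]{Corollary}

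\begin{document}
\title[Rings of Jacobi forms and singularities of normal functions]{Rings of Jacobi forms are finitely generated exactly for nonsingular normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every admissible normal function has a bigraded ring of Jacobi forms, which for the universal abelian variety is the ring of Siegel--Jacobi forms. We prove that its subrings of fixed or bounded relative index are finitely generated if and only if the normal function has no singularities in the sense of Green and Griffiths. In that case we obtain a Baily--Borel compactification of the mixed period image. The main tool is a semiampleness criterion for nef line bundles in characteristic zero. As applications we settle finite generation for all abelian schemes, and we restate the Hodge conjecture as a failure of finite generation.
\end{abstract}
\maketitle
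\tableofcontents

\section{Introduction}

The ring of modular forms on a locally symmetric variety is finitely generated, and its $\Proj$ is the Baily--Borel compactification. Griffiths \cite{Gri} suggested that the same should hold for any polarized variation of pure Hodge structure, with modular forms replaced by sections of moderate growth of the Griffiths bundle. This was proved by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT}; see also Hu, Liu and Shen \cite{HLS}.

The simplest variations of mixed Hodge structure are normal functions. They carry a second natural line bundle, the biextension bundle of Hain \cite{Hain}. Under the name of theta bundle, it was used by Bakker, Brunebarbe and Tsimerman \cite{BBT} to prove that images of mixed period maps are quasi-projective. On the universal abelian variety the two bundles give the weight and the index of Siegel--Jacobi forms. Runge \cite{Run} claimed that the Siegel--Jacobi forms of bounded relative index form a finitely generated ring. Botero, Burgos Gil, Holmes and de Jong \cite{BBHJ} showed that they do not.

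So the mixed analogue of Griffiths' conjecture fails in the first example. In this paper we determine exactly when it holds.

\subsection{Statement of the main result}

Let $X$ be a smooth connected quasi-projective complex variety, and let $\oX$ be a smooth projective compactification whose boundary $D$ has simple normal crossings. Let $\V$ be a torsion-free polarized variation of $\Z$-Hodge structure of weight $-1$ on $X$. We assume that its monodromy around $D$ is unipotent, which can be arranged by a finite \'etale cover. Let $\nu$ be an admissible normal function, that is, an extension
\[
0\longrightarrow\V\longrightarrow\E\longrightarrow\Z\longrightarrow0
\]
of admissible variations of mixed Hodge structure. We write $\lambda=\bigotimes_p\det F^p$ for the Griffiths bundle of $\V$ and $B$ for the biextension bundle of $\nu$. Both have canonical hermitian metrics.

By a \emph{disc} we mean a holomorphic map $c\colon\Delta\to\oX$ with $c(\Delta^*)\subset X$. A \emph{Jacobi form} of weight $k$ and index $m$ is a holomorphic section $s$ of $\lambda^k\otimes B^m$ on $X$ of \emph{moderate growth}: for every disc $c$ and every $\epsilon>0$,
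\[
\|s(c(q))\|=O(|q|^{-\epsilon})\qquad(q\to0).
\]
We denote the space of these forms by $J_{k,m}(\nu)$. For the tautological normal function on the universal abelian variety it is the usual space of Siegel--Jacobi forms.

Following Green and Griffiths \cite{GG}, we call $\nu$ \emph{nonsingular at} $x\in\oX$ if $1\in\Z$ has a lift to $\E_\Q$ that is invariant under the local monodromy at $x$. We call $\nu$ \emph{nonsingular} if this holds at every point. This does not depend on $\oX$ (Corollary~\ref{cor:discs}).

\begin{introthm}[Theorem~\ref{thm:main}]\label{A}
The following are equivalent.
\begin{enumerate}
\item The normal function $\nu$ is nonsingular.
\item The algebra $\bigoplus_\ell J_{\ell k,\ell m}(\nu)$ is finitely generated for some, equivalently all, integers $k,m>0$.
\item The algebra $\bigoplus_{0\le m\le rk}J_{k,m}(\nu)$ is finitely generated for some, equivalently all, $r\in\Q_{>0}$.
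\end{enumerate}
\end{introthm}

There is no assumption on the Hodge numbers of $\V$ or on the period map. In particular the theorem applies to any admissible graded-polarized integral variation, through the normal function formed by the extension classes between adjacent weights.

\subsection{Baily--Borel compactifications}

The harder half of Theorem~\ref{A} is that singularities are the only obstruction. Let $\oB$ be Lear's extension of $B$ to a $\Q$-line bundle on $\oX$.

\begin{introthm}[Theorem~\ref{thm:semiample} and Corollary~\ref{cor:BB}]\label{B}
If $\nu$ is nonsingular, then $\lambda^k\otimes\oB^m$ is semiample for all $k,m>0$. If moreover every component of $D$ has nontrivial monodromy and the period map of $\E$ has finite fibres, then $\Proj\bigoplus_\ell J_{\ell k,\ell m}(\nu)$ is a normal projective compactification of $X$, independent of $k$, $m$ and $\oX$.
\end{introthm}

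For $\nu=0$ this is the theorem of \cite{BFMT}, which we use as an input. From that paper we also take the idea that local Hodge-theoretic functions need only separate points along one stratum, the remaining separation being done by algebraic sections. We turn this idea into a criterion for arbitrary nef line bundles (Theorem~\ref{thm:criterion}). Its proof needs no o-minimal geometry. Instead it lifts sections from thickenings, in the manner of Keel \cite{Keel} and Birkar \cite{Bir}.

\subsection{Applications}

\begin{introcor}[Corollary~\ref{cor:abelian}]\label{C}
The Jacobi forms of a fixed positive relative index on a polarized abelian scheme with unipotent local monodromy form a finitely generated ring if and only if the abelian scheme does not degenerate.
\end{introcor}

This contains the main theorem of \cite{BBHJ}. For a Kuga fibre variety it says that the ring is finitely generated exactly when the underlying Shimura variety is compact.

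A primitive Hodge class $\alpha$ of middle degree on a smooth projective variety defines a normal function $\nu_{\alpha,d}$ on the space of smooth hypersurface sections of degree $d$.

\begin{introcor}[Corollary~\ref{cor:hodge}]\label{D}
The Hodge conjecture holds if and only if, for every nontorsion class $\alpha$ as above, the ring $\bigoplus_\ell J_{\ell,\ell}(\nu_{\alpha,d})$ fails to be finitely generated for some $d$.
\end{introcor}

This is a reformulation, based on \cite{BFNP}; it proves no new case of the conjecture.

\subsection{Outline of the paper}

Section~\ref{sec:basic} describes the biextension bundle and its growth along discs. Section~\ref{sec:criterion} proves the semiampleness criterion. In Section~\ref{sec:null} we verify its hypotheses for a nonsingular normal function. The key point is that $\E$ splits topologically near any connected subvariety on which our bundle is numerically trivial. Section~\ref{sec:main} completes the proof of Theorem~\ref{A}. There, as in \cite{BBHJ}, finite generation forces a certain conical function to be piecewise linear. The applications are in Section~\ref{sec:appl}.

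\section{Basic definitions}\label{sec:basic}

\subsection{Limit mixed Hodge structures}

Let $Q$ be the polarization of $\V$. We write $\cV\subset\cE$ for the canonical extensions to $\oX$ of the flat bundles of $\V\subset\E$, and again $\lambda$ for the resulting extension of the Griffiths bundle. A \emph{lift} always means a lift of $1\in\Z$ unless stated otherwise.

Near $x\in\oX$ write $D=\{q_1\cdots q_r=0\}$ and $q_j=e^{2\pi i\zeta_j}$. Let $V\subset E$ be the spaces of multivalued flat sections. The monodromy logarithms $N_j$ are normalized so that the sections $\exp(\sum\zeta_jN_j)v$ generate $\cE$. Put $N(t)=\sum t_jN_j$. A disc has \emph{type} $t$ if $q_j$ vanishes to order $t_j$ along it. We use the following standard facts.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} \cite{Sch,CKS,Kas}. The Hodge filtration extends to subbundles of $\cE$. With the relative weight filtration $W$ it defines a mixed Hodge structure on $E$, an extension of $\Z(0)$ by $V$, and each $N_j$ has type $(-1,-1)$. For $t>0$, the filtration $W$ on $V$ is the monodromy filtration of $N(t)$ centred at $-1$, and $Q(\cdot,N(t)^k\cdot)$ polarizes the primitive part of $\Gr_{k-1}V$. Also $Q(W_a,W_b)=0$ if $a+b<-2$.
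\item\label{H2} \cite{Sch}. Along a disc, sections of $\cV$ have Hodge norm bounded by a power of $|\log|q||$, and invariant flat sections have bounded norm. A local generator of $\lambda$ and its inverse have moderate growth.
\item\label{H3} \cite{CKS,GGR,BFMT}. On each stratum of $(\oX,D)$ the $\Gr_kV$ form polarizable variations. If a curve with generic point in the stratum has $\lambda$-degree zero, their period maps are constant on it. If $I\subset J$ are the index sets of incident strata, then $W(J)$ is the weight filtration relative to $W(I)$ of any $\sum_{j\in J\setminus I}t_jN_j$ with all $t_j>0$.
\item\label{H4} \cite[\S4, in particular 4.6]{Sai}. Let $\cK\subset\cK'$ be the direct images on $\oX$ of the local systems $\V\subset\E$. Rationally they underlie complexes of mixed Hodge modules. Hence the cohomology groups of their pullbacks to any variety carry functorial mixed Hodge structures. Their stalks are the substructures $\bigcap_j\ker N_j$ of $V$ and $E$, and on strata they are admissible variations. Note that $\cK_x\subset W_{-1}V$.
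\end{enumerate}
We write $I^{a,b}$ for Deligne's bigrading of a mixed Hodge structure. Finally we use the following theorem.

\begin{thm}[{\cite[Corollary 1.3]{BFMT}}]\label{thm:BFMT}
The Griffiths bundle of a polarizable integral pure variation on $X$ with unipotent local monodromy is semiample on $\oX$.
\end{thm}

We fix a morphism $f\colon\oX\to Y$ such that a power of $\lambda$ is the pullback of an ample line bundle on $Y$.

\subsection{The biextension bundle}

Locally on $X$ choose a flat integral lift $e$ and a holomorphic lift $h\in F^0\cE$. There is a unique real lift $\rho\in F^0\cE$, and it is smooth. Put $z=h-e$ and $\beta=\rho-e$. The line bundle $B$ has local generators $\sigma(e,h)$, subject to
\begin{equation}\label{eq:cocycle}
\sigma(e+n,h+u)=\exp 2\pi i\big(Q(n+u,z)+Q(n,u)\big)\,\sigma(e,h)
\end{equation}
for $n\in\V_\Z$ and $u\in F^0\cV$. Applying $(n,u)$ and then $(n',u')$ gives the exponent for $(n+n',u+u')$ plus the integer $Q(n,n')$, so the relations are consistent. Since $z-\beta\in F^0\cV$ and $F^0\cV$ is isotropic, the formula
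\begin{equation}\label{eq:metric}
-\log\|\sigma(e,h)\|=2\pi\im Q(z,\beta)
\end{equation}
defines a metric. On the universal abelian variety this is the invariant metric of index one.

Griffiths transversality and the reality of $\rho$ give $\partial\beta\in\cV^{-1,0}$ and $\bar\partial\beta\in\cV^{0,-1}$. Hence $\bar\partial Q(z,\beta)=Q(\beta,\bar\partial\beta)$. Adding the conjugate identity and applying $d$ gives
\begin{equation}\label{eq:curv}
c_1(B)=Q(d\beta\wedge d\beta)=2Q(\partial\beta\wedge\bar\partial\beta).
\end{equation}
This form is semipositive, with kernel $\ker d\beta$. So for $k,m>0$ the form $c_1(\lambda^k\otimes B^m)$ is semipositive, and it is positive where the period map of $\E$ is immersive.

Replacing $\nu$ by $a\nu$ replaces $B$ by $B^{a^2}$. A graded domain over $\C$ is finitely generated if and only if a Veronese subring is. We may therefore replace $\nu$ by a multiple whenever convenient.

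\subsection{The extension to the boundary}

The results of this subsection are essentially due to Lear, Pearlstein \cite{Pea}, and Brosnan and Pearlstein \cite{BP}. We give short proofs, since we need explicit generators.

Fix $x\in D$ and a rational lift $e_*\in W_0E$. For $t\in\Z_{\ge0}^r$ there is a rational lift $e_t$ with $N(t)e_t=0$. For $t>0$ this holds because $N(t)e_*\in W_{-2}V=N(t)W_0V$; in general one moves to a nearby point. Put
\[
\mu(t)=Q\big(e_*-e_t,N(t)e_*\big),\qquad \delta_x(t)=\sum_jt_j\mu(\varepsilon_j)-\mu(t),
\]
where the $\varepsilon_j$ are the unit vectors. The number $\mu(t)$ does not depend on $e_t$. Changing $e_*$ changes $\mu$ by a linear function, so the \emph{height jump} $\delta_x$ depends on neither choice.

\begin{prop}\label{prop:lear}
After replacing $\nu$ by a multiple, $B$ extends to a line bundle $\oB$ on $\oX$ such that a generator $\tau$ at $x$ satisfies
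\begin{equation}\label{eq:jump}
-\log\|\tau\|=\delta_x(t)\log|q|+O(1)
\end{equation}
along every disc of type $t$ centred at $x$. If there is an invariant integral lift $e$ at $x$, then $\delta_x=0$ and $\sigma(e,h)$ is a generator for every local lift $h\in F^0\cE$.
\end{prop}

\begin{proof}
Fix a lift $h\in F^0\cE$ near $x$, and put $\tilde e=\exp(\sum\zeta_jN_j)e_*$. For a flat lift $e$ put $w=\tilde e-e$. The form $Q(w,dw)$ is closed, because $Q(N_ie_*,N_je_*)\in Q(W_{-2},W_{-2})=0$. For integral $e$ set
\[
\tau'=\exp2\pi i\Big(Q(w,z)+\int Q(w,dw)\Big)\,\sigma(e,h).
\]
By \eqref{eq:cocycle}, changing $e$ multiplies $\tau'$ by a constant, and changing $h$ multiplies it by a unit. By \eqref{eq:metric},
\begin{equation}\label{eq:norm}
-\log\|\tau'\|=2\pi\im\Big(Q(w,z)+\int Q(w,dw)+Q(z,\beta)\Big).
\end{equation}
The right hand side changes only by a constant if $e$ is replaced by any real flat lift.

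Restrict to a disc of type $t\in\Z^r_{\ge0}$ and take $e=e_t$. Then $w$ and $z$ are sections of $\cV$ on the disc, so $Q(w,z)$ is bounded. By strictness we may take $h(0)\in\ker N(t)$ along the disc. Then $z$ is an invariant flat section plus $q$ times a section of $\cV$. By \ref{H2} the norm of $z$ is bounded. Hence so are the norm of $\beta$ and $Q(z,\beta)$. Finally $\tilde e=\exp(\zeta N(t))e'$ with $q=e^{2\pi i\zeta}$ and $e'\in e_*+W_{-2}$ holomorphic in $q$. It follows that $Q(w,dw)-\mu(t)\,d\zeta$ is holomorphic. Thus \eqref{eq:norm} gives $\log\|\tau'\|=\mu(t)\log|q|+O(1)$.

Passing to a multiple, we may assume that all $e_{\varepsilon_j}$ and $\mu(\varepsilon_j)$ are integral. The same computation then shows that $\tau'$ is single-valued. Put $\tau=\tau'\prod q_j^{-\mu(\varepsilon_j)}$; it satisfies \eqref{eq:jump}. The ratio of two such local generators is bounded above and below on every disc transversal to the smooth part of $D$, so it extends to a unit. Hence the generators define a line bundle on $\oX$. For the last assertion take $e_*=e$.
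\end{proof}

\begin{lem}\label{lem:nonlinear}
The following are equivalent:
\begin{enumerate}
\item $\nu$ is nonsingular at $x$;
\item the lifts $e_t$, $t\in\Z^r_{>0}$, can be chosen with bounded denominators;
\item $\delta_x$ is linear on some nonempty open subcone of the positive orthant.
\end{enumerate}
\end{lem}

\begin{proof}
Clearly (1) implies (2). For $t>0$ the map $N(t)\colon\Gr_0V\to\Gr_{-2}V$ is an isomorphism. So the class $\bar e_t\in\Gr_0E$ is the unique lift killed by $N(t)$. It has type $(0,0)$ and depends continuously on $t$. Under (2) it is constant, which gives (3).

Assume (3), and take an integral $t$ in the subcone. We may compute $\mu$ with $e_*=e_t$. Define $b_j\in\Gr_0V$ by $N(t)b_j=N_j\bar e_t$. Then
\[
\mu(t+s\varepsilon_j)=s^2Q(b_j,N(t)b_j)+O(s^3).
\]
The class $b_j$ is rational of type $(0,0)$. It is primitive, since $N(t)^2b_j=N_jN(t)\bar e_t=0$. By linearity of $\mu$ and \ref{H1} we get $b_j=0$. Let $v\in I^{0,0}(E)$ represent $\bar e_t$. Then $N_jv\in I^{-1,-1}$ has zero class in $\Gr_{-2}$, so $N_jv=0$ for all $j$. Thus there is an invariant complex lift, and hence a rational one.
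\end{proof}

\begin{cor}\label{cor:discs}
The normal function $\nu$ is nonsingular if and only if a fixed multiple of it has an invariant integral lift along every disc. It suffices to test discs that meet a given dense Zariski open subset of $X$. \qed
\end{cor}

\subsection{Jacobi forms}

For $x\in D$ and $t\in\Z^r_{>0}$, let $v_t$ be the monomial valuation at $x$ with $v_t(q_j)=t_j$. It is the order of vanishing along a general disc of type $t$ centred near $x$, and a lower bound for the order along any such disc. For a fixed function $s$, the map $t\mapsto v_t(s)$ is the minimum of finitely many linear functions. By \ref{H2} and Proposition~\ref{prop:lear},
\begin{equation}\label{eq:val}
J_{k,m}(\nu)=\big\{s\in H^0(\oX,\lambda^k\otimes\oB^m):\ v_t(s)\ge m\delta_x(t)\text{ for all }x,t\big\}.
\end{equation}
In particular $J_{k,m}(\nu)$ does not change when $X$ is replaced by a dense open subset.

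\section{A criterion for semiampleness}\label{sec:criterion}

In this section $\oX$ is any smooth complex projective variety and $L$ is a nef line bundle on it. A Zariski closed subset is \emph{null} if $L$ has degree zero on every curve in it. Neighbourhoods are taken in the classical topology.

\begin{thm}\label{thm:criterion}
Assume the following.
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} Every point lies in a largest connected null subset, called its \emph{null class}.
\item\label{S2} Every null class has a neighbourhood on which some positive power of $L$ is holomorphically trivial.
\item\label{S3} Every irreducible subvariety on which $L$ is not big is covered by null curves.
\item\label{S4} Let $(F_t)_{t\in T}$ be an algebraic family of connected null subsets over an irreducible variety. For $t$ in a dense Zariski open subset of $T$, there is a holomorphic map $\varphi$ from a neighbourhood of $F_t$ to some $\C^N$ with this property: if $t'$ is close to $t$ and $\varphi(F_{t'})=\varphi(F_t)$, then $F_{t'}$ and $F_t$ lie in the same null class.
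\end{enumerate}
Then $L$ is semiample.
\end{thm}

We prove that $L|_Z$ is semiample for every closed subscheme $Z\subset\oX$, by noetherian induction on the support. So fix $Z$, and assume the statement for all subschemes with smaller support. By \ref{S1}, the maximal connected null subsets of $Z$ partition $Z$. We call them \emph{$Z$-classes}.

\subsection{A generic quotient}

Let $k\subset\C$ be a countable algebraically closed field over which $Z$ and $L$ are defined. A $Z$-class, with its reduced structure, is a point of the Hilbert scheme of $Z$. The group $\operatorname{Aut}(\C/k)$ permutes the $Z$-classes. Hence a $Z$-class that contains a nonempty subscheme defined over a finitely generated extension of $k$ is itself defined over that extension. In particular its Hilbert point has transcendence degree at most $\dim Z$.

Choose a $Z$-class whose Hilbert point $t_0$ has maximal transcendence degree $n$. Let $\overline T$ be the closure of $t_0$ over $k$, and let $(F_t)_{t\in\overline T}$ be the universal family. Every $F_t$ is connected, by Zariski's connectedness theorem. Every $F_t$ is null, since an irreducible variety of dimension $d$ is null exactly when the nonnegative number $L\cdot A^{d-1}$ vanishes on it, for $A$ ample. If $t$ is generic over $k$, then $F_t$ is a $Z$-class.

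\begin{lem}\label{lem:open}
For every sufficiently small dense open $T\subset\overline T$, each $F_t$ with $t\in T$ meets no other member of the family, and $U=\bigcup_{t\in T}F_t$ is Zariski open in $Z$.
\end{lem}

\begin{proof}
Let $\overline T'$ be the closure over $k$ of the Hilbert point of any $Z$-class. Suppose that $F_{t'}$ meets $F_{t_0}$ for some $t'\in\overline T'$. Then $F_{t'}\subset F_{t_0}$ as sets, so $k(t_0)\subset k(t')$. Thus
\[
n\le\trdeg k(t')\le\dim\overline T'\le n.
\]
So $t'$ is generic in $\overline T'$, and $F_{t'}$ is a $Z$-class. It follows that $t'=t_0$ and $\overline T'=\overline T$.

Taking $\overline T'=\overline T$ shows that $F_{t_0}$ meets no other member. Taking the $Z$-class of a generic point of a component of $Z$ shows that every component meeting $F_{t_0}$ is covered by the family over $\overline T$. Both properties are constructible over $k$, so they hold for all $t$ in a dense open set $T$. The complement of $U$ is then the union of the components that are not covered and of the $F_t$ with $t\notin T$. This is closed.
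\end{proof}

The total space of the family over $T$ maps properly and bijectively to $U$. We obtain a proper continuous map $g\colon U\to T$. Give $U$ its structure of open subscheme of $Z$.

\begin{lem}\label{lem:morphism}
After shrinking $T$, the map $g$ underlies a morphism of schemes.
\end{lem}

\begin{proof}
Assume that $T$ is affine with an \'etale map $(u_1,\dots,u_n)$ to $\mathbb A^n$. Apply \ref{S4} at a point $t$ that is generic over $k$. The map $\varphi$ is constant on each compact connected $F_{t'}$, so it induces a continuous map $\bar\varphi$ near $t$. Its graph is analytic by Remmert's theorem, so $\bar\varphi$ is holomorphic.

Now $F_t$ is a connected component of the intersection of a null class with $Z$. Hence $t$ is isolated in its fibre of $\bar\varphi$, and $\bar\varphi$ is immersive at some nearby point. Compose $\varphi$ with a local left inverse of $\bar\varphi$ there. We find a nonempty classical open set $T_1\subset T$ over which $g$ is the restriction of a holomorphic map on an open subset of $\oX$.

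For $u\in\cO(T)$, the function $u\circ g$ is regular on the reduced total space of the family, which is finite over $U_\red$. The locus where it is not regular on $U_\red$ is Zariski closed and misses $g^{-1}(T_1)$. Removing its image from $T$, for finitely many generators $u$, we obtain a morphism $U_\red\to T$.

Let $\cN$ be the nilradical of $\cO_U$, and let $U_i$ be defined by $\cN^i$. Suppose that $g$ underlies a morphism $g_i\colon U_i\to T$. The sheaf $\cN/\cN^{i+1}$ is a coherent $\cO_{U_i}$-module. So the obstruction to lifting $u_j\circ g$ from $U_\red$ to $U_{i+1}$ is a section of the coherent sheaf $R^1g_{i*}(\cN/\cN^{i+1})$ on $T$. A holomorphic lift exists over $T_1$. By GAGA the section vanishes on $T_1$, hence on a dense Zariski open set. After shrinking $T$ all $u_j\circ g$ lift, and \'etaleness gives $g_{i+1}\colon U_{i+1}\to T$. We conclude by induction on $i$.
\end{proof}

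\subsection{Descent of the line bundle}

Let $\widetilde Z\subset Z\times\overline T$ be the scheme-theoretic closure of the graph of $g$. The projection $\pi\colon\widetilde Z\to Z$ is an isomorphism over $U$. Let $\widetilde Z\xrightarrow{p}S\to\overline T$ be the Stein factorization, so that $p_*\cO_{\widetilde Z}=\cO_S$. The scheme $S$ is projective and irreducible of dimension $n$, and may be nonreduced.

\begin{lem}\label{lem:descent}
After replacing $L$ by a power, $\pi^*L\cong p^*M$ for a nef line bundle $M$ on $S$ that is big on $S_\red$.
\end{lem}

\begin{proof}
Each fibre of $p$ maps into a null class. By \ref{S2} and compactness, a fixed power of $\pi^*L$ is trivial locally over $S$ in the classical topology. By GAGA its direct image $M$ is a line bundle with the required pullback. It is nef.

Choose an irreducible subvariety $Z_1\subset Z$ such that $Z_1\cap U\to T$ is dominant and generically finite. If $M$ is not big, then $L|_{Z_1}$ is not big. By \ref{S3}, a very general point $x\in Z_1$ lies on a null curve in $Z_1$. This curve lies in the $Z$-class $F_{g(x)}$, which meets $Z_1$ in a finite set. This is a contradiction.
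\end{proof}

\subsection{Lifting sections}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $A$ be very ample on $S$. Since $M$ is nef, $h^1(S,\mathcal F\otimes M^b)=O(b^{n-1})$ for every coherent sheaf $\mathcal F$ \cite[1.4.40]{Laz}. Apply this to the nilradical twisted by $A^{-1}$. As $M$ is big on $S_\red$, some $M^b\otimes A^{-1}$ has a section $s$ that is not nilpotent.

Let $S'$ be the union of the zero set of $s$ and the preimage of $\overline T\setminus T$. Identify $U'=p^{-1}(S\setminus S')$ with a nonempty open subset of $Z$. Let $Z'$ be its complement, with ideal $\fc$. We need two consequences of the Artin--Rees lemma for proper morphisms \cite[3.3.2 and 4.1.7]{EGA}.
\begin{enumerate}[label=(\alph*)]
\item There is $r$ such that, if a section $\tilde u$ of $\pi^*L^\ell$ and a section $u$ of $L^\ell\otimes\cO_Z/\fc^r$ agree modulo $\fc^r\cO_{\widetilde Z}$, then $\tilde u$ comes from a section of $L^\ell$ on $Z$ that is congruent to $u$ modulo $\fc$.
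\item For every ideal $\fa\subset\cO_S$ there is $c$ such that every section of $p^*M^\ell$ modulo $\fa^c\cO_{\widetilde Z}$ is congruent modulo $\fa\cO_{\widetilde Z}$ to the pullback of a section of $M^\ell\otimes\cO_S/\fa$.
\end{enumerate}
Here $r$ and $c$ do not depend on $\ell$. For (a), note that the kernel and cokernel of $\cO_Z\to\pi_*\cO_{\widetilde Z}$ are supported on $Z'$. So some $\fc^{r'}$ injects into $\pi_*\cO_{\widetilde Z}$, and its image contains $\pi_*(\fc^r\cO_{\widetilde Z})$ for $r\gg0$. Local lifts of $u$ can therefore be corrected uniquely by sections of $\fc^{r'}$ so as to give $\tilde u$, and then they glue. For (b), choose $c'$ with $p_*(\fa^{c'}\cO_{\widetilde Z})\subset\fa$. For $c\gg c'$, the reduction modulo $\fa^{c'}\cO_{\widetilde Z}$ of a section modulo $\fa^c\cO_{\widetilde Z}$ comes locally from $S$. The local preimages agree modulo $\fa$.

Choose an ideal $\fb$ with zero set $S'$ such that $\fb\cO_{\widetilde Z}\subset\fc^r\cO_{\widetilde Z}$. Let $\fb_0\subset\fb$ be the subsheaf killed by a power of $s$. Let $\fa\subset\fb$ be the ideal $s^j\fb$. For large $j$,
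\[
\fa\otimes M^\ell\cong(\fb/\fb_0)\otimes A^j\otimes M^{\ell-bj}.
\]
By Fujita's vanishing theorem \cite[1.4.35]{Laz} and Castelnuovo--Mumford regularity, we can fix $j$ so that this sheaf is globally generated and has no $H^1$ for all $\ell\ge bj$. By (a) with $u=0$, its sections come from $Z$. So $L^\ell|_Z$ has no base point on $U'$.

Take $c$ as in (b), and $r_1\ge r$ with $\fc^{r_1}\cO_{\widetilde Z}\subset\fa^c\cO_{\widetilde Z}$. By induction $L^\ell\otimes\cO_Z/\fc^{r_1}$ is globally generated for some $\ell\ge bj$. Let $u$ be one of its sections. By (b) it gives a section of $M^\ell\otimes\cO_S/\fa$, which lifts to $S$. By (a) the lift gives a section of $L^\ell$ on $Z$ that is congruent to $u$ modulo $\fc$. So $L^\ell|_Z$ has no base point on $Z'$ either.
\end{proof}

\section{Null subvarieties of a nonsingular normal function}\label{sec:null}

In this section $\nu$ is nonsingular. Passing to a multiple, we assume that it has an invariant integral lift at every point, so that
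\begin{equation}\label{eq:K}
0\longrightarrow\cK\longrightarrow\cK'\longrightarrow\Z\longrightarrow0
\end{equation}
is exact on $\oX$. Fix $k,m>0$ and put $L=\lambda^k\otimes\oB^m$.

\subsection{The limit normal function}

For $x\in\oX$ put $P_x=\cK_x/(\cK_x\cap W_{-2})$. This lies in the primitive part of $\Gr_{-1}V$, so it is a $\Z$-Hodge structure of weight $-1$ polarized by $Q$. The extension $\cK'_x/(\cK_x\cap W_{-2})$ defines a point $\nu_x$ of the intermediate Jacobian $\Jac(P_x)$.

Let $c\colon S\to\oX$ be a morphism from a smooth connected projective variety. Suppose that the complement $S^\circ$ of a simple normal crossings divisor maps into one stratum. The $P_x$ and $\nu_x$ form a polarized variation $\mathbb P$ and an admissible normal function $\nu_S$ on $S^\circ$. The invariant integral lifts of $\nu$ induce such lifts for $\nu_S$ at every point of $S$.

\begin{lem}\label{lem:c1}
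We have $c_1(c^*\oB)=c_1(\oB(\nu_S))$ in $H^2(S,\Z)$. The bundle $\oB$ is nef. If $S$ is a curve and $\deg c^*\oB=0$, then the class of $\nu_S$ in $H^1(S^\circ,\mathbb P_\Q)$ is zero.
\end{lem}

\begin{proof}
Choose invariant integral lifts $e_a$ on an open cover of $\oX$, and put $n_{ab}=e_b-e_a$. By Proposition~\ref{prop:lear} and the remark after \eqref{eq:cocycle}, the \v Cech cocycle $Q(n_{ab},n_{bc})$ represents $c_1(\oB)$, up to a universal sign. The form $Q$ on $c^*\cK$ factors through $\mathbb P$. So the pullback of this cocycle is the cocycle for $\oB(\nu_S)$.

If $S$ is a curve, the metric of $\oB(\nu_S)$ has bounded subharmonic potentials at the punctures. Its degree is therefore the integral of \eqref{eq:curv} over $S^\circ$. This is nonnegative, and vanishes only if the real lift $\rho$ of $\nu_S$ is flat.
\end{proof}

Thus $L$ is nef. A connected null subset for $L$ lies in a fibre of $f$, and $\oB$ is numerically trivial on it.

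Suppose that $c(S)$ lies in a fibre of $f$. By \ref{H3} the variation $\mathbb P$ has constant period map, hence finite monodromy. After replacing $S$ by a generically finite cover it is a constant Hodge structure $P$. Then $\nu_S$ extends to a holomorphic map
\begin{equation}\label{eq:alb}
a_S\colon S\longrightarrow\Jac(P).
\end{equation}
By \eqref{eq:curv} and Lemma~\ref{lem:c1}, the class $c_1(c^*\oB)$ contains a smooth semipositive form with kernel $\ker da_S$. So the fibres of $a_S$, which are algebraic by Chow's theorem, have null images in $\oX$. Moreover $c^*\oB$ is big if $a_S$ is generically finite.

\begin{lem}\label{lem:finite}
Fix $y\in Y$, a polarized $\Z$-Hodge structure $H$ of weight $-1$, a point $\xi\in\Jac(H)$ and an integer $b>0$. There is a null subset of $\oX$ containing every $x\in f^{-1}(y)$ for which some isometric embedding of $\Z$-Hodge structures $H\to P_x$ sends $\xi$ to $b\nu_x$.
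\end{lem}

\begin{proof}
By noetherian induction it suffices to treat a dense open subset of an irreducible subvariety of $f^{-1}(y)$. Cover this subvariety by some $S$ as in \eqref{eq:alb}. The embeddings $H\to P$ in question preserve the positive definite Hodge norms, so there are finitely many. Hence the relevant points of $S^\circ$ lie in finitely many fibres of $a_S$.
\end{proof}

\subsection{Flat structures near a null subvariety}

We will check local constancy on curves, as follows.

\begin{lem}\label{lem:curves}
Let $\mathcal G$ be the direct image on $\oX$ of a locally constant sheaf of sets on $X$, and let $F\subset\oX$ be Zariski closed. Let $s_x\in\mathcal G_x$, $x\in F$, be germs whose pullback to every smooth projective curve mapping to $F$ is a section. Then they come from a section of $\mathcal G$ on a neighbourhood of $F$.
\end{lem}

\begin{proof}
The set where two sections of a pullback of $\mathcal G$ agree is open and closed. Extend $s_x$ to a polydisc around $x$. Every point of $F$ close to $x$ is joined to $x$ by a connected piece of an algebraic curve in $F$ inside this polydisc. To see this, project each component of $F$ finitely onto an affine space and take preimages of lines. So the extension agrees with the given germs near $x$, and these form a section over $F$. A section over a compact set extends to a neighbourhood.
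\end{proof}

For $x\in\oX$ consider the following filtration of the limit mixed Hodge structure $V$:
\[
\Phi_p=\sum_lF^{l-p}\cap W_l=\bigoplus_{b\le p}I^{a,b}.
\]
It is stable under every $N_j$. So it is independent of the coordinates and defines a germ of a flat filtration at $x$. The next statement is the constancy of the reduced limit filtration, which we learned from the work of Green, Griffiths and Robles \cite{GGR}.

\begin{prop}\label{prop:flat}
For $y\in Y$, the germs $W$ and $\Phi$ at the points of $f^{-1}(y)$ come from flat filtrations of $\V_\C$ on a neighbourhood of $f^{-1}(y)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:curves} we may restrict to a curve, generically in a stratum with index set $I$. On that stratum $W$ is flat, and by \ref{H3} the Hodge filtration on $\Gr^W$ is constant. By transversality, differentiation sends $F^a\cap W_l$ into $F^a\cap W_l+F^{a-1}\cap W_{l-1}$. So $\Phi$ is flat there.

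Consider a point $q=0$ of the curve in a deeper stratum, with index set $J$. The local monodromy logarithm $N'=\sum_{j\in J\setminus I}t_jN_j$ has all $t_j>0$. It acts trivially on $\Gr^{W(I)}$, since a polarized Hodge structure has no nontrivial unipotent automorphism. By \ref{H3} we get $W(J)=W(I)$.

Let $F(q)$ be the Hodge filtration in the canonical frame of $\cV$. For $q\neq0$ the limit filtration is $\exp(\zeta N'+N''(q))F(q)$, where $N''$ is a holomorphic combination of the $N_j$. So $(F(q),W)$ is a mixed Hodge structure for all small $q$, including $q=0$. The numbers $\dim F^a(q)\cap W_l$ are semicontinuous, and their sum over $a$ is determined by $W$. Hence they are constant, and $\Phi(F(q),W)$ tends to $\Phi(J)$. The flat filtration $\Phi(I)$ is stable under $N'$, so
\[
\Phi(I)=\exp(N''(q))\,\Phi(F(q),W)\longrightarrow\exp(N''(0))\,\Phi(J)=\Phi(J).\qedhere
\]
\end{proof}

The conjugate of $\Phi_{-1}$ is $\bigoplus_{a<0}I^{a,b}$. Its canonical extension is therefore a holomorphic subbundle $\Psi\subset\cV$ such that, near $f^{-1}(y)$,
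\begin{equation}\label{eq:split}
\cV=F^0\cV\oplus\Psi.
\end{equation}

\begin{prop}\label{prop:split}
Let $F$ be a null subset. Then $H^0(F,\cK'_\Q)$ contains a lift of $1$.
\end{prop}

\begin{proof}
First let $c\colon S\to F$ be a smooth projective curve. The sequence \eqref{eq:K} gives a morphism of mixed Hodge structures $\partial\colon\Q(0)\to H^1(S,c^*\cK_\Q)$. We claim that it is zero.

Lift $\partial(1)$ to a class $\gamma\in H^1_c(S^\circ,c^*\cK_\Q)$. By Lemma~\ref{lem:c1}, the image of $\gamma$ in $H^1_c(S^\circ,\mathbb P_\Q)$ dies in $H^1(S^\circ,\mathbb P_\Q)$. It therefore comes from the local invariants of $\mathbb P$ at the punctures, which have weights $\le-1$. The group $H^1_c(S^\circ,W_{-2}c^*\cK_\Q)$ also has weights $\le-1$. By strictness $\gamma\in W_{-1}$. So $\partial(1)\in W_{-1}$, and $\partial=0$.

For $x\in F$, the stalk $\cK_x$ has negative weights. So there is a unique lift $v_x\in I^{0,0}(\cK'_x)$. By the claim, $I^{0,0}$ of $H^0(S,c^*\cK')$ contains a lift. By functoriality of the bigrading, its value at every point is the corresponding $v_x$. By Lemma~\ref{lem:curves} the $v_x$ form a section of $\cK'_\C$ over $F$. Hence there is also a rational section lifting $1$.
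\end{proof}

Let $F$ be a connected null subset, and put
\[
\Lambda=H^0(F,\cK),\qquad\Lambda'=H^0(F,\cK'),\qquad H=\Lambda/(\Lambda\cap W_{-2}).
\]
By Proposition~\ref{prop:split}, the mixed Hodge structure $\Lambda'$ is an extension of $b\Z$ by $\Lambda$ for some $b>0$. It defines a point $\xi\in\Jac(H)$. We call $(H,\xi,b)$ the \emph{invariant} of $F$. For each $x\in F$, the map $\Lambda'\to\cK'_x$ is an injective morphism of mixed Hodge structures. By strictness we conclude:
\begin{equation}\label{eq:inv}
H\to P_x\text{ is an isometric embedding that sends }\xi\text{ to }b\nu_x.
\end{equation}
In particular $Q$ polarizes $H$.

\subsection{Semiampleness}

\begin{thm}\label{thm:semiample}
If $\nu$ is nonsingular, then $L=\lambda^k\otimes\oB^m$ is semiample for all $k,m>0$.
\end{thm}

\begin{proof}
We verify the hypotheses of Theorem~\ref{thm:criterion}.

\ref{S1}. Fix $x$. Among the connected null subsets containing $x$, choose $F_0$ with $\Lambda'$ of minimal rank. For every such subset, $\Lambda'$ is a saturated sublattice of $\cK'_x$. So every connected null $F\supset F_0$ has the same $\Lambda'$, and the same invariant, as $F_0$. By \eqref{eq:inv} and Lemma~\ref{lem:finite}, all these $F$ lie in a single null subset. Its connected component through $x$ is the null class of $x$.

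\ref{S2}. Let $F$ be connected and null, with invariant $(H,\xi,b)$. Choose $e\in\Lambda'$ lifting $b$, and extend it to a neighbourhood of $F$. By \eqref{eq:split} there is a unique holomorphic section $z$ of $\Psi$ near $F$ with $e+z\in F^0\cE$. By Proposition~\ref{prop:lear} for $b\nu$, the section $\sigma(e,e+z)$ trivializes $\oB^{b^2}$ near $F$. A power of $\lambda$ is trivial near $F$ because $F$ lies in a fibre of $f$.

\ref{S3}. Suppose that $L$ is not big on an irreducible subvariety $Z$. Let $Z_y$ be a component of a general fibre of $f|_Z$, of dimension $n$. Since $\lambda$ and $\oB$ are nef, we have $\lambda^{\dim Z-n}\cdot\oB^n\cdot Z=0$. Hence $n>0$ and $\oB$ is not big on $Z_y$. So the map \eqref{eq:alb}, for a generically finite cover of $Z_y$, has positive-dimensional fibres. This gives null curves through the general point of $Z_y$, and by specialization through every point of $Z$.

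\ref{S4}. By proper base change, the groups $H^0(F_t,\cK')$ are the stalks of a constructible sheaf on $T$. Take $t$ in the dense Zariski open set where this sheaf is locally constant. Put $F=F_t$ and $y=f(F)$, and keep the notation of the proof of \ref{S2}. Extend a basis $v_1,\dots,v_l$ of $\Lambda$ to a neighbourhood of $F$. Let $\varphi$ consist of local coordinates of $Y$ at $y$, composed with $f$, and of the holomorphic functions
\[
Q(z,v_1),\ \dots,\ Q(z,v_l).
\]

Let $t'$ be close to $t$ with $\varphi(F_{t'})=\varphi(F)$, and let $x'\in F_{t'}$. Then $F_{t'}\subset f^{-1}(y)$, and restriction identifies $\Lambda'$ with $H^0(F_{t'},\cK')$. We claim that $F_{t'}$ has the same invariant as $F$.

The lattice $H$ is the quotient of $\Lambda$ by the radical of $Q$. Its Hodge filtration at $x'$ is induced by the subspaces $\Phi_p\cap\Lambda_\C$, which do not depend on $x'$ by Proposition~\ref{prop:flat}. Next, $\Lambda'$ is a mixed Hodge substructure at $x'$, so $e+v\in F^0$ for some $v\in\Lambda_\C$. Then $z(x')$ is the component of $v$ in $\bigoplus_{a<0}I^{a,b}$, and therefore lies in $\Lambda_\C$. Its image in $H_\C$ represents the extension class. As $Q$ is nondegenerate on $H$, this image is determined by $\varphi(x')$. This proves the claim.

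By \eqref{eq:inv} and Lemma~\ref{lem:finite}, all such $F_{t'}$ lie, together with $F$, in one null subset. That subset has finitely many connected components. For $t'$ close to $t$, the set $F_{t'}$ lies in the component containing $F$.
\end{proof}

\section{Proof of the main result}\label{sec:main}

We return to an arbitrary admissible normal function. Fix $k,m>0$, and put $L=\lambda^k\otimes\oB^m$ and $R(\nu)=\bigoplus_\ell J_{\ell k,\ell m}(\nu)$.

\subsection{Jacobi forms detect the height jump}

\begin{prop}\label{prop:sharp}
Assume that the period map of $\E$ is generically immersive. Then for all $x\in D$ and $t\in\Z_{>0}^r$,
\[
\inf\big\{v_t(s)/\ell:\ \ell>0,\ 0\ne s\in J_{\ell k,\ell m}(\nu)\big\}=m\delta_x(t).
\]
\end{prop}

\begin{proof}
The inequality $\ge$ is \eqref{eq:val}. For the converse we may assume that $t$ is primitive. Then $v_t$ is the order along a toric divisor over $\oX$, of log discrepancy $\sum t_j=v_t(D)$.

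Let $\psi$ be a local weight of the metric of $L$. It is plurisubharmonic on $X$, and it is $o(\log|q|)$ on discs transversal to the smooth part of $D$. By the maximum principle on these discs it is locally bounded above there, so it extends plurisubharmonically across $D$. The same argument on a toric blow-up, with \eqref{eq:jump}, shows that its generic Lelong number along the divisor of $v_t$ is $v_t(\psi)=m\delta_x(t)$.

Let $\cI(\ell\psi)$ be the multiplier ideal. Let $G=K_{\oX}\otimes A^{\dim X+1}$ with $A$ very ample. We use three known facts.
\begin{enumerate}[label=(\roman*)]
\item $\ell v_t(\psi)-v_t(D)\le v_t(\cI(\ell\psi))\le\ell v_t(\psi)$, by integrability and Demailly's approximation theorem \cite{Dem}.
\item $G\otimes L^\ell\otimes\cI(\ell\psi)$ is globally generated, by Nadel vanishing and Castelnuovo--Mumford regularity \cite{Dem}.
\item If $\psi$ has positive non-pluripolar mass, then for any line bundle $G'$ the dimension of $H^0(G'\otimes L^\ell\otimes\cI(\ell\psi))$ grows like $\ell^{\dim X}$ \cite[Theorem 1.1]{DX}.
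\end{enumerate}
The mass is positive because $c_1(L)$ is smooth on $X$ and positive at a general point. So for some $\ell_0$ there is a nonzero section $s_0$ of $G^{-1}(-2D)\otimes L^{\ell_0}\otimes\cI(\ell_0\psi)$. By (i) and (ii) there is a section $s_\ell$ of $G\otimes L^\ell\otimes\cI(\ell\psi)$ with $v_t(s_\ell)\le\ell m\delta_x(t)$.

Let $s_D$ be the canonical section of $\cO(D)$. The first inequality in (i) holds for all $x$ and $t$. So by \eqref{eq:val} the product $s_\ell s_0s_D^2$ lies in $R(\nu)$, in degree $\ell+\ell_0$. Now let $\ell\to\infty$.
\end{proof}

\subsection{Reduction to the period image}

\begin{lem}\label{lem:dominant}
Let $g\colon X\to Z$ be a dominant morphism of smooth varieties, and let $\nu=g^*\nu'$ with $\nu'$ admissible with unipotent local monodromy. Then $\nu$ is nonsingular if and only if $\nu'$ is, and $R(\nu)$ is finitely generated if and only if $R(\nu')$ is.
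\end{lem}

\begin{proof}
We may shrink $X$ and $Z$. So assume that $g$ is a smooth surjection $X\to Z_1$ with connected fibres, followed by a finite \'etale map $Z_1\to Z$. The field of convergent Puiseux series is algebraically closed, so every disc in $Z$ or $Z_1$ lifts to $X$ after a ramified base change. Such a base change does not alter the invariants of a unipotent monodromy. The first assertion follows from Corollary~\ref{cor:discs}.

On a fibre of $X\to Z_1$, a Jacobi form is a holomorphic function of moderate growth, hence constant. So the Jacobi forms on $X$ and on $Z_1$ are the same. Taking symmetric functions over the sheets of $Z_1\to Z$ shows that every element of $R(\nu)$ is integral over $R(\nu')$, of bounded degree. The second assertion follows from the finiteness of normalization and the Artin--Tate lemma.
\end{proof}

\begin{thm}\label{thm:main}
The conditions of Theorem~\ref{A} are equivalent.
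\end{thm}

\begin{proof}
Suppose that $\nu$ is nonsingular. Passing to a multiple, \eqref{eq:val} gives $J_{k,m}(\nu)=H^0(\oX,\lambda^k\otimes\oB^m)$. By Zariski's theorem, the multisection ring of finitely many semiample line bundles is finitely generated. So (2) follows from Theorem~\ref{thm:semiample}. The two boundary rays of the cone $0\le m\le rk$ are semiample by Theorems~\ref{thm:BFMT} and~\ref{thm:semiample}, which gives (3).

If (3) holds for some $r$, then (2) holds for $m/k=r$, because the algebra of the ray $m=rk$ is a quotient of the algebra in (3).

It remains to show that $\nu$ is nonsingular if $R(\nu)$ is finitely generated. By Lemma~\ref{lem:dominant} we may pass to the cover on which $\E/3\E$ is trivial. The period map then takes values in a quotient of a mixed period domain by a neat group. By \cite[Theorem 1.1]{BBT} it is a dominant algebraic morphism followed by a closed analytic immersion. So $\nu$ descends to a smooth dense open subset of the image. The descended normal function is admissible, since admissibility can be tested on discs after a ramified base change. By Lemma~\ref{lem:dominant} again, we may assume that the period map is immersive.

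Let $s_1,\dots,s_n$ generate $R(\nu)$, in degrees $\ell_1,\dots,\ell_n$. Proposition~\ref{prop:sharp} gives
\[
m\delta_x(t)=\min_i v_t(s_i)/\ell_i.
\]
Hence $\delta_x$ is piecewise linear for every $x$. By Lemma~\ref{lem:nonlinear}, $\nu$ is nonsingular.
\end{proof}

\begin{cor}\label{cor:BB}
Let $\nu$ be nonsingular. Then $X^*=\Proj R(\nu)$ is a normal projective variety, independent of $k$, $m$ and $\oX$. There is a morphism $\oX\to X^*$ with connected fibres. It contracts a curve meeting $X$ if and only if the period map of $\E$ is constant on that curve. If every component of $D$ has nontrivial monodromy, then $X$ is the preimage of an open subset of $X^*$. If moreover the period map has finite fibres, then $X\to X^*$ is an open immersion.
\end{cor}

\begin{proof}
Take the contraction defined by the semiample bundle $L$. It contracts exactly the curves on which both $\lambda$ and $\oB$ have degree zero, so it does not depend on $k$ and $m$. The description of contracted curves meeting $X$ follows from \eqref{eq:curv}. If all boundary monodromies are nontrivial, then $X$ is the locus where the filtration $W$ on $V$ is trivial. By Proposition~\ref{prop:flat}, $X$ is then a union of null classes. The last assertion follows from Zariski's main theorem.
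\end{proof}

\section{Abelian schemes and the Hodge conjecture}\label{sec:appl}

\begin{cor}\label{cor:abelian}
Let $X\to S$ be a polarized abelian scheme over a smooth quasi-projective variety, with unipotent monodromy around the boundary of a simple normal crossings compactification $\overline S$. Let $\nu$ be the tautological normal function on $X$. For $k,m>0$, the ring $\bigoplus_\ell J_{\ell k,\ell m}(\nu)$ is finitely generated if and only if $X$ extends to an abelian scheme over $\overline S$.
\end{cor}

\begin{proof}
If $X$ extends, then so does $\nu$, and it is nonsingular. Otherwise there is an algebraic curve in $S$ with a puncture whose monodromy logarithm $N$ is nonzero. Choose $v\in V_\Z$ with primitive image in $V_\Z/\ker N$. After a ramified base change, the torsion section $v/n$ defines a disc for $X$. Along it, $a\nu$ has an invariant integral lift only if $av/n\in V_\Z+(\ker N)_\Q$, that is, only if $n$ divides $a$. As $n$ is arbitrary, $\nu$ is singular by Corollary~\ref{cor:discs}. Now apply Theorem~\ref{thm:main}.
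\end{proof}

Let $M$ be a smooth projective variety of dimension $2n$ with a very ample line bundle $A$, and let $\alpha\in H^{2n}(M,\Z)$ be a primitive nontorsion Hodge class. It defines an admissible normal function on the space of smooth members of $|A^d|$, with values in the vanishing cohomology \cite{GG,BFNP}. Let $\nu_{\alpha,d}$ be its pullback to a finite \'etale cover with unipotent local monodromy.

\begin{cor}\label{cor:hodge}
The Hodge conjecture holds for all smooth complex projective varieties if and only if, for every triple $(M,A,\alpha)$, there is $d>0$ such that $\bigoplus_\ell J_{\ell,\ell}(\nu_{\alpha,d})$ is not finitely generated.
\end{cor}

\begin{proof}
By \cite{BFNP}, in the form recalled in \cite[\S1]{BP}, the Hodge conjecture is equivalent to the following statement: for every triple there is $d$ such that the normal function is singular at some point of a resolution of the discriminant in $|A^d|$. Rational singularities are unaffected by local Kummer covers. So by Lemma~\ref{lem:nonlinear} and Corollary~\ref{cor:discs} this says that $\nu_{\alpha,d}$ is singular. Now apply Theorem~\ref{thm:main}.
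\end{proof}

\end{document}
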